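# The rational homotopy groups of Top(d) and of diffeomorphism groups of discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boavida de Brito and Weiss proved that, in codimension at least three, topological embeddings of Euclidean spaces are the same as maps of little discs operads. We determine what happens rationally in codimension zero. For d = 6 and all d ≥ 8, this computes every rational homotopy group of Top(d) and of BDiff_∂(D^d) in terms of graph homology, Pontryagin classes and K_*(ℤ).

## 1. Introduction

Let Top(d) be the homeomorphism group of ℝ^d and let E_d be the little d-discs operad. Mapping spaces of operads are derived, and (co)homology is rational unless stated otherwise.

By [BW3], the space St_{d,m} of locally flat embeddings ℝ^m → ℝ^d is equivalent to Map(E_m,E_d) when d−m ≥ 3 and d ≥ 5. The analogous statement for m = d is false [KK1]. That case governs diffeomorphisms of discs, through Morlet's equivalence BDiff_∂(D^d) ≃ Ω^d_0(Top(d)/O(d)).

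**Theorem A.** *Let d = 6 or d ≥ 8, and let i ≥ d+2. The map*

$$\pi_i\mathrm{Top}(d)\otimes\mathbb Q\longrightarrow(\pi_i\mathrm{Top}\otimes\mathbb Q)\oplus\pi_i\mathrm{Aut}(E_d^{\mathbb Q})$$

*is surjective. It is an isomorphism if d is even. If d is odd, its kernel is isomorphic to K_{i−d+1}(ℤ)⊗ℚ.*

For i ≤ d+1 it is classical that Top(d) and O(d) have the same rational homotopy groups.

Let GC_d be Kontsevich's complex of connected graphs with all vertices at least trivalent. A graph with e edges and v vertices has degree (d−1)e−dv, and the differential contracts edges.

**Theorem B.** *Let d = 6 or d ≥ 8. For every j ≥ 1,*

$$\pi_j B\mathrm{Diff}_\partial(D^d)\otimes\mathbb Q\;\cong\;H^j(GC_d)^\vee\;\oplus\;P_j\;\oplus\;\begin{cases}K_{j+1}(\mathbb Z)\otimes\mathbb Q& d\text{ odd},\\ 0& d\text{ even},\end{cases}$$

*where P_j = ℚ if j ≥ d−1 and j+d ≡ 3 mod 4, and P_j = 0 otherwise.*

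For example, take d = 6 and use the tables of graph homology in [FTW]. Below degree 30 there is a basis with elements in degrees 5, 9, …, 29 and in degrees 6, 14, 15, 22, 23, 26, 27, 27.

**Previous results.**

- Farrell and Hsiang [FH] computed these groups in the concordance stable range, which by Igusa is at least about d/3.
- For d = 2n, Kupers and Randal-Williams [KRW3, KRW4] computed them outside the bands [2r(n−2)−1, 2r(n−1)+1], r ≥ 2. These bands cover all large degrees.
- For d = 2n+1, Krannich and Randal-Williams [KrRW] computed them for j ≤ 3n−8.
- Watanabe [Wa] realised the classes of trivalent graphs. Botvinnik and Watanabe [BoW] realised further classes in large even dimensions.
- Weiss [We] discovered the unstable Pontryagin classes. Krannich and Kupers [KK2] constructed a rational section of BSTop(d) → BSTop.

To our knowledge, for each fixed d ≥ 4 only finitely many of the groups were known. Theorem A is the description of homotopy groups proposed by Randal-Williams in his ICM address [RW1]. He phrases it in terms of orthogonal calculus. We make no claim about Taylor towers, about the unrationalised Aut(E_d), or about d = 4, 5, 7.

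**Method.** Multiple disjunction expresses the moduli space of framed discs as a homotopy limit of moduli spaces of large genus. This gives a spectral sequence starting from graph cohomology (§6). The same construction applies to the complement of an unknotted disc. There the relative answer is known from [BW3] and [FTW], which forces the relative spectral sequence to collapse. Moving a small disc around a meridian of the unknot then transports the collapse to codimension zero (§7).

Studying discs through manifolds of large genus is Weiss's idea [We]. I recall the suggestion of descending to genus zero from Kupers and Randal-Williams, and claim no priority for it. Sections 4 and 5 adapt their methods [KRW1, KRW2] and an argument of Felder, Naef and Willwacher [FNW].

**Conventions.** We treat two cases together. In the *even case*, d = 2n with n ≥ 3. In the *odd case*, d = 2n+1 with n ≥ 4. Put m = d−n−1. We write Q for the derived indecomposables of an augmented commutative differential graded algebra (cdga).

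## 2. Graph complexes

### 2.1. Undirected graphs

For p ∈ {2n, 2n+1}, let GC_p^{ℓ,h} be spanned by connected graphs with at least one vertex, first Betti number ℓ and h hairs. Vertices have valence at least three, counting hairs. Loops and multiple edges are allowed. Thus GC_p = ⊕_ℓ GC_p^{ℓ,0}.

To fix signs, read a graph as a formal integral

$$\int_{u_1}\cdots\int_{u_v}\ \prod_{\text{edges}}\theta_{uu'}\prod_{\text{hairs}}x_u ,\qquad |{\textstyle\int}|=-p,\quad|\theta|=p-1,\quad|x|=n,$$

subject to the Koszul rule and θ_{uu'} = (−1)^p θ_{u'u}. The differential sends θ_{uu'} to a formal diagonal class δ_{uu'}, where ∫_u δ_{uu'}f_u = f_{u'} and δ_{uu} = 0. So it contracts the edges that are not loops. A graph with v vertices has degree nh+(p−1)(ℓ−1)−v.

**Lemma 2.1.** *For ℓ ≥ 1, the groups H^{j+1}(GC_{2n}^{ℓ,h}) and H^j(GC_{2n+1}^{ℓ,h}) are never both nonzero.*

*Proof.* If the first group involves graphs with v vertices, the second involves graphs with v+ℓ vertices. Trivalence gives v+ℓ ≤ 2ℓ−2+h, so the first involves graphs with e ≤ 2ℓ−3+h edges. For (ℓ,h) = (1,1) there are none.

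Otherwise, after numbering the hairs, the first complex computes the reduced homology $\tilde H_{e-1}(\Delta_{\ell,h})$ of the tropical moduli space. This vanishes for e−1 < 2ℓ−3+h [CGP]. Now take coinvariants for the permutations of the hairs. ∎

### 2.2. Graphs with legs

Let H_a and H_b be finite-dimensional vector spaces in degrees n and d−n, with a perfect pairing. In the even case H = H_a = H_b, and the pairing is graded symmetric. In the odd case H = H_a ⊕ H_b. Let Σ b_i⊗a_i be the copairing, with the signs of the Künneth decomposition of a diagonal class.

We now use possibly disconnected graphs with p = d, having hairs and also *legs* labelled linearly by H. All vertices must be *admissible*, in the following sense.

- In the even case, edges are undirected, and a vertex is admissible if its valence is at least three.
- In the odd case, each half-edge has type a or b. A leg has the type of its label, and a hair has type a. An edge θ_{uu'} has type b at u and type a at u', and there is no relation reversing it. A vertex is admissible if it has a half-edge of type b, and either has valence at least three or has type (b,b).

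Let 𝖠_X(H) be the span of these graphs, with disjoint union as product and with differential

$$\theta_{uu'}\longmapsto\delta_{uu'}-\sum_i (b_i)_u(a_i)_{u'} .$$

This contracts an edge or cuts it into two legs. Both operations preserve admissibility. Let 𝖠_D(H) be the version without hairs. Both are free algebras on the connected graphs, and the differential lowers the number of edges, so they are Sullivan algebras.

Put w = Σ_u(val(u)−2). In the even case a graph has degree nw−e, and 2e ≤ 3w. In the odd case it has degree nw+Σ_u(b_u−1)−e, where b_u counts half-edges of type b at u. There e ≤ 2w, by counting half-edges of type a. In both cases the generators have positive degree, are finite in number in each degree, and satisfy

$$\text{degree}\ \ge\ \tfrac32 w. \tag{1}$$

**Lemma 2.2.** *Let H_S = ⊕_{s∈S}H_s be an orthogonal sum, for S ⊂ {1,…,k}. Projecting labels makes S ↦ Q𝖠_Z(H_S) a contravariant cube, for Z = D or X. The cofibre of*

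$$\operatorname*{hocolim}_{S\ne\emptyset}Q\mathsf A_Z(H_S)\longrightarrow Q\mathsf A_Z(0)$$

*has no cohomology below degree k/2−3.*

*Proof.* Split the graphs according to which summands H_s occur on their legs. This shows that the total homotopy fibre is the strict total kernel, which is spanned by connected graphs involving all k summands. These have w ≥ k−2. Apply (1) and shift by k. ∎

Write 𝖪 = Q𝖠_X(0) = ⊕𝖪^{ℓ,h}. Let 𝖪_0 be its hairless part and 𝖪_+ the part with hairs. By (1), 𝖪 lies in degrees at least two. In the even case 𝖪^{ℓ,h} = GC_d^{ℓ,h}.

Define ρ: 𝖪_+ → 𝖪_0, of degree −n, as follows. If a graph has exactly one hair and deleting it leaves an admissible graph, ρ deletes it. Otherwise ρ is zero. This is a chain map: if deletion would leave an inadmissible bivalent vertex between two edges, the contractions of those two edges cancel.

**Lemma 2.3** (compare [TW, CGP]). *The map ρ is surjective on cohomology.*

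*Proof.* The map s(γ) = Σ_u (val(u)−2) x_u γ is a chain map, because val−2 is additive under contraction. We have ρs = 2ℓ−2, and ℓ ≥ 2 on 𝖪_0. ∎

The next lemma is a variant of results of Willwacher and Živković on oriented graphs [Wi, Ži].

**Lemma 2.4.** *In the odd case, 𝖪^{0,h} = 0, and for ℓ ≥ 1*

$$H^j(\mathsf K^{\ell,h})\cong H^j(GC_{2n}^{\ell,h})\oplus H^j(GC_{2n+1}^{\ell,h}).$$

*Proof.* Erasing the bivalent vertices of a graph in 𝖪 leaves a graph γ as in §2.1, say with v vertices and e edges. The original graph is determined by γ and the set β of its half-edges of type b. This set contains at least one half-edge at each vertex and at most one half of each edge. The edges it misses are those that carried a bivalent vertex. Thus v ≤ |β| ≤ e, which excludes ℓ = 0.

For ℓ ≥ 1 we define degree-preserving chain maps

$$GC_{2n}^{\ell,h}\xrightarrow{\ \iota\ }\mathsf K^{\ell,h}\xrightarrow{\ \pi\ }GC_{2n+1}^{\ell,h}. \tag{2}$$

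The map π kills graphs with a bivalent vertex and forgets types on the others. It is a chain map because the two contractions at a bivalent vertex give θ_{uu'}+θ_{u'u}.

The map ι sends γ to (−1)^e times the sum of all (γ,β) with |β| = v. For such β, the vertices of the subdivided graph correspond bijectively to the edges of γ, and we order them accordingly. Contractions at bivalent vertices cancel in pairs. Indeed, a set of size v+1 arises from exactly two sets β, whose orderings differ by a transposition. The remaining contractions produce each term of ι of the differential exactly once.

The composite πι is zero. This is clear if ℓ ≥ 2, since then v < e. If ℓ = 1 and the cycle has length r, there are two sets β. They differ by an r-cycle of vertices and the reversal of r edges, so their images cancel.

Filter (2) by v. Before taking coinvariants for Aut(γ), the graded piece of 𝖪 is the complex K(γ) spanned by the sets β, whose differential adds a half-edge.

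For a set J of vertices, let P_J be the analogous complex of all β that contain at most one half of each edge and no half-edge at J. Inclusion–exclusion gives an exact sequence

$$0\to K(\gamma)\to P_\emptyset\to\bigoplus_{|J|=1}P_J\to\cdots\to\bigoplus_{|J|=v}P_J\to0 .$$

Each P_J is a tensor product over the edges. If J is nonempty and proper, an edge leaving J contributes an acyclic factor. The last term is ℚ. The complex P_∅ has one-dimensional cohomology, at |β| = e, and π detects it.

Hence H(K(γ)) → H(P_∅) is onto, with one-dimensional kernel at |β| = v. That is the lowest degree of K(γ), so the nonzero cocycle ι(γ) spans the kernel. Thus (2) is a cofibre sequence. Its connecting map vanishes by Lemma 2.1. ∎

## 3. Input from codimension at least three

### 3.1. Operads

We use the following results of Fresse, Turchin and Willwacher [FTW, FW].

**(F1)** For p ≥ 3 and j ≥ 0, π_{j+p}Aut(E_p^ℚ) ≅ H^j(GC_p)^∨. The degree on binary operations gives a homomorphism π_0Aut(E_p^ℚ) → ℚ^×, split by the grading automorphisms φ_λ. Its kernel is zero or a copy of ℚ of weight one. So every automorphism of degree λ ≠ 1 is conjugate to φ_λ.

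**(F2)** For p−r ≥ 3, the map Map(E_r,E_p) → Map(E_r,E_p^ℚ) is a rational equivalence of simply connected spaces. The rational homotopy groups are hairy graph homology. For r = p−n−1 this says

$$\pi_{j+r+1}\otimes\mathbb Q\cong\bigoplus_{\ell\ge0,\ h\ge1}H^j(GC_p^{\ell,h})^\vee ,$$

apart from one extra class in π_{p−r} when p−r is even. This is the line graph, with (ℓ,h) = (0,2).

**(F3)** This computation is homogeneous for the gradings of the two operads. Precomposition with φ_μ and postcomposition with φ_λ act on the (ℓ,h) summand by μ^{h−1}λ^{ℓ+h−1}.

Maps of these operads are the same as maps of their configuration categories [BW1, §7]. By [BW2], product with ℝ is induced by a functor −⊠con(ℝ) on simplicial spaces over the nerve of finite sets. This functor is built degreewise from products and homotopy colimits, so it preserves rational homology equivalences. For r,p ≥ 3 it therefore gives maps

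$$\mathrm{st}:\mathrm{Map}(E_r^{\mathbb Q},E_p^{\mathbb Q})\to\mathrm{Map}(E_{r+1}^{\mathbb Q},E_{p+1}^{\mathbb Q}),$$

compatible with composition and with f ↦ f×id_ℝ. Compare [KK2].

In the even case, let 𝐓_j, 𝐔_j and 𝐒_j be π_{j+d}⊗ℚ of Top(d), Aut(E_d^ℚ) and St_{d,m}. In the odd case, use instead the pairs

$$(\mathrm{Top}(d),\mathrm{Top}(d-1)),\quad(\mathrm{Aut}(E_d^{\mathbb Q}),\mathrm{Aut}(E_{d-1}^{\mathbb Q})),\quad(\mathrm{St}_{d,m},\mathrm{St}_{d-1,m-1}).$$

By [BW3] and (F2), restriction to ℝ^m factors as

$$\mathbf T_j\longrightarrow\mathbf U_j\longrightarrow\mathbf S_j . \tag{3}$$

**Proposition 3.1.** *For j ≥ 2, dim 𝐔_j ≤ dim H^j(𝖪_0) and dim 𝐒_{j−n} ≥ dim H^j(𝖪_+).*

*Proof.* The even case is (F1) and (F2). In the odd case, the first inequality follows from (F1) and Lemma 2.4.

For the second, note that st preserves the degree of an automorphism of E_r^ℚ. Such an automorphism acts by its degree on π_4Map(E_r,E_{r+4})⊗ℚ = ℚ. This group is generated by the bottom cell of the linear Stiefel manifold, which is detected by the Euler class of the normal spherical fibration. So st is an isomorphism on it.

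By (F1), st(φ_λ) is therefore conjugate to φ_λ for λ ≠ 1. Apply (F3) with μ = 2 and λ = 3. Up to an automorphism of its target, the map π_*St_{2n,n−1}⊗ℚ → π_*St_{2n+1,n}⊗ℚ preserves ℓ and h. By Lemma 2.1 it vanishes on the summands with ℓ ≥ 1. These summands of source and target all contribute to the relative groups, and Lemma 2.4 gives the inequality. ∎

### 3.2. Framed moduli spaces

In ℝ^{n+1}×ℝ^m, consider the framed manifolds

$$\hat X=\{|y|\le2\}\times I^m,\qquad X=\{\tfrac12\le|y|\le2\}\times I^m,\qquad D_t=\{|y-t|\le\tfrac1{10}\}\times I^m .$$

Then $\hat X=X\cup\nu$, where ν is a tubular neighbourhood of 0×I^m. Put D = D_{t_0} for a fixed t_0 of length 3/2. The discs D_t with t ∈ S^n lie in X and miss D.

In the odd case, the face where the last coordinate is 1 is called *free*, and is denoted ∂_f. In the even case ∂_f is empty. The rest of the boundary is denoted ∂_0.

For such a manifold M, consider framings that are prescribed on ∂_0M and whose last vector is the outward normal on ∂_fM. Let ℳ(M) be the base component of their homotopy quotient by Diff_{∂_0}(M).

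The inclusions D_t ⊂ X give a based map ℳ(D) → Map(S^n,ℳ(X)). Since π_jMap(S^n,−) = π_j ⊕ π_{j+n}, we get a homomorphism

$$\mu:\pi_j\mathcal M(D)\to\pi_{j+n}\mathcal M(X).$$

**Proposition 3.2.** *For j ≥ 2, rationally π_jℳ(D) = 𝐓_j and π_jℳ(X) = 𝐓_j ⊕ 𝐒_{j−n}. Up to sign, μ is the composite (3).*

*Proof.* Take the even case. By smoothing theory [KS, BL], framed smooth and framed topological manifolds have the same moduli spaces. Changing the topological framing gives a map Map_∂(M,Top(d))_0 → ℳ(M), natural for our inclusions. For a disc it is an equivalence, by the Alexander trick.

The composite $\mathcal M(D)\to\mathcal M(X)\to\mathcal M(\hat X)$ is an equivalence. By isotopy extension, the fibre of the second map is, on base components, the space of embeddings of ν in $\hat X$ modulo immersions. By Lashof's theorem [La, Theorem A], passing to the underlying topological embedding of the core identifies this with

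$$\mathrm{hofib}\big(\mathrm{Emb}^{\mathrm{top}}_\partial(D^m,D^d)\to\Omega^m\mathrm{St}_{d,m}\big)\simeq\Omega^{m+1}\mathrm{St}_{d,m}.$$

This gives the splitting.

The fibre of $\mathrm{Map}_\partial(X,\mathrm{Top}(d))\to\mathrm{Map}_\partial(\hat X,\mathrm{Top}(d))$ is Ω^{m+1}Top(d). By construction it maps to Ω^{m+1}St_{d,m} by restriction. Finally, the analogue of μ for these mapping spaces is a rational isomorphism π_jΩ^dTop(d) → π_{j+n}Ω^{m+1}Top(d). Indeed, Top(d) is rationally a product of Eilenberg–Mac Lane spaces, and for those the assertion is Poincaré duality H_n(X) ≅ H^{m+1}(X,∂X).

In the odd case, make the same constructions with maps of pairs (M,∂_fM) → (Top(d),Top(d−1)). They commute with restriction to the free face. The claims follow by the five lemma from the argument just given, applied to ∂_fM and to M with its whole boundary fixed. ∎

## 4. Large genus: finiteness

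Let Z be D or X. Form M_g from Z by g boundary connected sums, at sites on the face of D where the first I-coordinate is 0.

- In the even case, attach W_{1,1} = S^n×S^n ∖ int D^{2n}.
- In the odd case, attach V_1 = S^n×D^{n+1}, with free boundary W_{1,1}, at sites adjacent to the free face.

The summands carry the standard framings used for stabilisation in [GRW, LF]. For Z = D, the manifold M_g is W_{g,1} or the handlebody V_g.

Put ℳ_g = ℳ(M_g), with one modification if Z = X. In that case we include a map x: M_g → K(ℤ,n) that is given on ∂_0 by the projection to S^n. Since H^{<n}(M_g,∂_0;ℤ) = 0, this only passes to a covering space. We also write x for the resulting cohomology class. For Z = D put x = 0.

Define local systems on ℳ_g by

$$H_b=\{b\in H^{d-n}(M_g,\partial M_g):\textstyle\int xb=0\},$$

with H_a = H_b in the even case and H_a = H^n(M_g,∂_0M_g) in the odd case. They form a system H = H_g as in §2.2.

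Let Γ_g be its monodromy group, 𝐆_g the Zariski closure of Γ_g, and Y_g → ℳ_g the associated Γ_g-cover.

The attaching sites range over a disc of dimension 2n−1, whose ordered configuration spaces are simply connected. Moving the sites therefore makes the homotopy and homology groups in this section functors on FI, the category of finite sets and injections.

Call an FI-module of π_1ℳ_g-representations U_g *tame* if it is finitely generated and, for some k independent of g, every composition factor of U_g occurs in ⊕_{i≤k}H_g^{⊗i}. Tameness passes to subquotients, extensions and tensor products [CEF]. Call a system of groups *tame* if it has an invariant subnormal series of bounded length whose quotients are finitely generated abelian and rationally tame.

**Lemma 4.1.** *Let N be a compact, simply connected, parallelisable p-manifold. Let P ⊂ N be a compact codimension zero submanifold, built from ∂_0P = P∩∂N by handles of index at most p−3.*

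*For q ≥ 1, the group π_qEmb_{∂_0}(P,N) has a subnormal series with finitely generated abelian quotients. Rationally these are obtained from ℚ, H_\*(N) and H^\*(P,∂_0P) by tensor products, subquotients and extensions. The number of steps is bounded in terms of p and q. All this is natural for oriented embeddings N → N' that carry (P,∂_0P) onto (P',∂_0P').*

*Proof.* By [GW, GK], only boundedly many layers of the embedding calculus tower contribute. The first is a space of sections over (P,∂_0P), with fibre the frame bundle of N. The k-th is a space of sections over the unordered configuration space of P, prescribed near the diagonals and ∂_0P. Its fibre is the total fibre of the cube J ↦ Conf_J(N), J ⊂ {1,…,k}.

The homology of Conf_J(N) is built from tensor powers of H_*(N), by the Cohen–Taylor spectral sequence. These spaces are simply connected, so their rational homotopy groups are built from tensor powers of their homology. By Mayer–Vietoris, the cohomology of P^k relative to the diagonals and the boundary condition is built from tensor powers of H^*(P,∂_0P). Now apply obstruction theory to the section spaces, and take Σ_k-invariants. ∎

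**Proposition 4.2.** *The group Γ_g has finite index in O_{g,g}(ℤ) or Sp_{2g}(ℤ) in the even case, and in GL_g(ℤ) in the odd case. For q ≥ 1, the groups π_qY_g and H_q(Y_g) are tame.*

*Proof. Step 1: higher homotopy groups with fixed boundary.* Let N_g be W_{g,1} or V_g, of dimension p, and let q ≥ 1. The group π_1ℳ_g acts on π_qDiff_∂(N_g) by conjugation, after filling in ν or restricting to the free face if necessary.

Remove a small half-disc at the fixed boundary to get P ⊂ N_g. There is a fibre sequence

$$\mathrm{Diff}_\partial(D^p)\to\mathrm{Diff}_\partial(N_g)\to\mathrm{Emb}_{\partial_0}(P,N_g).$$

Conjugation is trivial on the fibre, whose homotopy groups are finitely generated since p ≠ 4, 5, 7 [Ku]. The handles of P have index p−n. So Lemma 4.1 gives finite generation as groups and the condition on composition factors.

Next, Diff_∂(N_g) is the fibre of the map from Diff_∂(N_{g+1}) to the space of embeddings of the thickened cocores of the last summand. The source of these embeddings is independent of g. By Lemma 4.1, the cokernel of π_qDiff_∂(N_g) → π_qDiff_∂(N_{g+1}) is rationally a finitely generated FI-module. If it is generated in degrees at most r, then π_qDiff_∂(N_g)⊗ℚ is generated in degrees at most r+1. So π_qDiff_∂(N_g) is tame.

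*Step 2: Z = D.* In the odd case use the fibration Diff_∂(V_g) → Diff_{∂_0}(V_g) → Diff_∂(W_{g,1}). Thus in both cases π_qDiff_{∂_0}(M_g) is tame for q ≥ 1.

For q = 0 we use the calculations of Kreck and Wall; see [Kre, Kra]. The image of the mapping class group has finite index in the stated arithmetic group. Its kernel is built from Hom(H_n(M_g;ℤ), Sπ_nSO(n)) and one further group. Here Sπ_nSO(n) is the image of π_nSO(n) in π_nSO(n+1). In the even case the further group is the finite group Θ_{2n+1}. In the odd case it is a subgroup of Hom(H_n(V_g;ℤ), H_{n+1}(V_g,∂V_g;ℤ)), recording the action on H_n(W_{g,1};ℤ). So the kernel is tame.

*Step 3: Z = X.* The group Diff_{∂_0}(M_g) is the fibre of the map from Diff_{∂_0}(M_g∪ν) to the space of embeddings of ν. By Lemma 4.1, that space has tame π_q for q ≥ 1. In the odd case, apply the lemma to both base and fibre of restriction to the free face. So the tameness assertions of Step 2 hold for X too.

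*Step 4: framings.* By obstruction theory, the space of framings has tame π_q for q ≥ 1. Hence π_qY_g is tame.

Take Z = D. Twisting the n-handles acts trivially on homology. It changes the framing along their cores by arbitrary elements of the image of π_nSO(n) → π_nSO(d), which has finite index. Framings that agree on the cores form finitely many homotopy classes, because π_{2n}SO(2n) and π_{2n+1}S^{2n} are finite.

So the mapping classes acting trivially on H have finitely many orbits on homotopy classes of framings. It follows that Γ_g has finite index. The monodromy group for X contains that for D.

*Step 5: homology.* The group π_1Y_g acts trivially on H, hence unipotently on every tame module. The homology of a finitely generated abelian group A with coefficients in a unipotent module U is computed by the Koszul complex Λ^*(A⊗ℚ)⊗U. Tameness of H_q(Y_g) now follows from the Serre spectral sequences of the Postnikov tower, refined at π_1 by its series. ∎

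Unipotence has a second consequence. Relative Sullivan models apply at each stage of this tower [Ha, §20]. So H^j(QA_{PL}(Y_g)) is dual to π_jY_g⊗ℚ for j ≥ 2.

We use Borel's theorem in the following form [Bo, LS, Ts]. For every algebraic representation U of 𝐆_g,

$$H^q(\Gamma_g;U)\cong B^q\otimes U^{\Gamma_g}\qquad(g\gg q), \tag{4}$$

with a bound independent of U. Here B is the free graded-commutative algebra on a graded space Λ. In the even case, Λ has as basis the signature classes σ_i, of degrees 4i−2n > 0. In the odd case, Λ is dual to K_{>0}(ℤ)⊗ℚ.

**Corollary 4.3.** *For g ≫ q,k, the stabilisation map on H_q(ℳ_g;H^{⊗k}) is injective.*

*Proof.* For large g, (4) with q = 1 shows that extensions of algebraic representations of Γ_g split. By (4) again, the relevant terms of the Serre spectral sequence over BΓ_g are then (B^r)^∨⊗(H_s(Y_g)⊗H^{⊗k})_{Γ_g}. These are finitely generated FI-modules, so the abutment is one too. A finitely generated FI-module has eventually injective transition maps [CEF]. ∎

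## 5. Large genus: cohomology

Let 𝒪 be the ring of regular functions on 𝐆_g, viewed as a local system of algebras. Put C(ℳ_g) = A_{PL}(ℳ_g;𝒪), and define C(BΓ_g) likewise. Augment both by evaluating at the base point and at 1 ∈ 𝐆_g. Their cohomology groups are 𝐆_g-representations, and

$$\mathrm{Hom}_{\mathbf G_g}(U,H^*C(\mathcal M_g))=H^*(\mathcal M_g;U^\vee).$$

**Lemma 5.1.** *There is a natural cofibre sequence QC(BΓ_g) → QC(ℳ_g) → QA_{PL}(Y_g).*

*Proof.* It suffices to show that ℚ⊗^L_{C(BΓ_g)}C(ℳ_g) → A_{PL}(Y_g) is an equivalence. As a module, C(ℳ_g) is C^*(Γ_g;A_{PL}(Y_g)⊗𝒪). Filter A_{PL}(Y_g) by its truncations and then by composition series. By Proposition 4.2 the pieces are algebraic representations U.

The coaction identifies U⊗𝒪 with U_{triv}⊗𝒪. So C^*(Γ_g;U⊗𝒪) is the free C(BΓ_g)-module on U, and the claim holds for each piece. ∎

Let π: 𝒯 → ℳ_g be the universal bundle. The spaces H_a and H_b lie in the lowest nonzero cohomology of their respective pairs. So their elements extend uniquely to classes

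$$a\in H^n(\mathcal T,\partial_0\mathcal T;\mathcal O),\qquad b\in H^{d-n}(\mathcal T,\partial\mathcal T;\mathcal O).$$

The class x² is canonically trivial on ∂_0𝒯, where x factors through S^n. Hence the product of the labels at an admissible vertex without edges is a class relative to ∂𝒯.

Define an algebra map

$$\kappa:\mathsf A_Z(H)\to H^*C(\mathcal M_g)$$

by sending such a vertex to the fibre integral of that product, and sending graphs with edges to zero. It commutes with stabilisation. It also commutes with the inclusion D ⊂ X, which sets x = 0.

**Lemma 5.2.** *The map κ is a chain map.*

*Proof.* Only graphs with one edge need checking. For Z = D, omit the terms involving x and ξ below.

By Leray–Hirsch, H^*(𝒯;𝒪) is free over H^*C(ℳ_g) on 1, x and the a_i. Choose a constant point and a constant meridian sphere in a collar of the fixed boundary, and let ω and ξ be their Thom classes. Up to signs, the dual basis is ω, ξ and the b_i.

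Suppose the edge joins two different vertices. Let f and f' be the products of the other labels at its b-end and its a-end. By admissibility, f contains a leg or x², so it vanishes on the collar. Its expansion in the basis therefore involves only the a_i. This gives

$$\pi_!(ff')=\sum_i\pm\,\pi_!(fb_i)\,\pi_!(a_if'),$$

which says that contracting and cutting have the same image.

Suppose the edge is a loop, and the other labels have product f. The fibrewise diagonal class is Σb_i⊗a_i+ω⊗1±ξ⊗x. Its restriction to the diagonal is the vertical Euler class, relative to the normal vector field on the boundary. The last framing vector is nowhere zero and is normal to the free face. So this Euler class, and hence Σb_ia_i, is supported in the collar of ∂_0.

Thus π_!(Σb_ia_if) vanishes if f contains a leg or x². If f = x, it is an integral over the constant collar and has positive degree, so it vanishes again. ∎

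We need the stable homology theorems of Galatius and Randal-Williams [GRW] in the even case, and of Lobo Fernandes [LF, Theorems A* and B] in the odd case. We use them in the following form.

> Add to the framing an n-connected map from M_g to a simply connected space L, prescribed on ∂_0. In the even case put L' = ∅. In the odd case let ∂_fM_g map n-connectedly to a subspace L' ⊂ L, with M_g∪_{∂_f}L' → L being (n+1)-connected. As g → ∞, the Pontryagin–Thom map from a component of the moduli space to a component of Ω^{∞+d}Σ^∞(L/L') is a homology isomorphism.

So the stable cohomology is freely generated by the fibre integrals of a basis of H^{>d}(L,L').

**Proposition 5.3.** *For g ≫ N, the map κ is an isomorphism on cohomology in degrees at most N. For Z = D, the space ℳ_g is rationally acyclic in those degrees.*

*Proof. Step 1: twisted cohomology.* Choose an even r > d+2 and finite-dimensional vector spaces U_a and U_b, with U_a = 0 in the even case. Apply the theorems to

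$$L=K(\mathbb Z,n)\times K(U_a^\vee,r)\times K(U_b^\vee,r),$$

omitting the first factor if Z = D. In the odd case, L' omits the last factor. The hypotheses hold because M_g and ∂_fM_g are wedges of n-spheres, and (M_g,∂_fM_g) is n-connected.

Expand the tautological classes on the universal bundle as

$$u=\sum u_ia_i\quad(u\in U_a),\qquad u=u_\omega\omega+u_\xi\xi+\sum u_ib_i\quad(u\in U_b).$$

The new moduli space fibres over ℳ_g with fibre a product of Eilenberg–Mac Lane spaces. By Leray–Hirsch, its cohomology is that of ℳ_g with coefficients in the free algebra on u_ω, u_ξ and the u_i.

The stable generators π_!(u) and π_!(xu), for u ∈ U_b, are u_ω and ±u_ξ. The other generators do not involve u_ω or u_ξ, because ω and ξ annihilate all legs, x², ω and ξ. They are exactly the pairing and the κ-classes of admissible vertices.

Cancel u_ω and u_ξ, and take the part that is multilinear in bases of U_a and U_b. We find that lim_g H^*(ℳ_g;(H^∨)^{⊗k}) has the following basis: graphs without edges whose legs are labelled by distinct elements of {1,…,k}, together with a matching of the remaining elements.

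This is finite-dimensional in each degree. By Corollary 4.3, it is the answer for all large finite g. Taking k = 0 proves the second assertion.

*Step 2: comparison.* By (1), (4) and Proposition 4.2, there is a bound k_0 independent of g such that all irreducible constituents of both sides of κ, in degrees at most N+1, occur in H^{⊗k} with k ≤ k_0. It suffices to apply Hom_{𝐆_g}(H^{⊗k},−).

For large g, the fundamental theorems of invariant theory describe Hom_{𝐆_g}(H^{⊗k},𝖠_Z(H)). It is spanned by the objects of Step 1, except that edges are now allowed, in two colours. Solid edges are the original ones. Dashed edges are pairs of legs labelled by the copairing.

Filter by the number of vertices. The remaining differential turns a solid edge into a dashed one. For each underlying graph we obtain the coinvariants, under a finite group, of a tensor product of acyclic complexes, one for each edge. Only graphs without edges contribute to cohomology, and κ maps these to the basis of Step 1. ∎

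## 6. Descent to genus zero

Fix k disjoint blocks of g attaching sites each. For S ⊂ {1,…,k}, attach summands at the blocks in S. We obtain cubes ℳ_S^Z, Y_S^Z, Γ_S and H_S.

*In range* will mean in all degrees at most N, where N is arbitrary, k ≫ N and g ≫ k. Losing a number of degrees that depends only on d is then harmless.

**Lemma 6.1.** *The map π_jℳ_∅ → π_j holim_{S≠∅}Y_S is an isomorphism for j ≥ 2 in range.*

*Proof.* Let M be the manifold with all blocks attached, or its free face, and let p = dim M. Let Q_s be the union of the thickened cocores in block s, and put Q_T = ∪_{s∈T}Q_s. The cocores have codimension n. By the multiple disjunction theorem [GK], the cube T ↦ Emb_∂(Q_T,M) is (3−p+k(n−2))-cartesian.

Use the fibre sequences Diff_∂(M∖Q_T) → Diff_∂(M) → Emb_∂(Q_T,M). They show that the total fibre of S ↦ Diff_∂(M_S) has connectivity tending to infinity with k, uniformly in g. The same follows for Diff_{∂_0}, by restriction to the free face.

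The cubes of framings are cartesian, so the same holds for the loop spaces of the framed moduli spaces. Passing to covering spaces does not change double loop spaces. ∎

Put P_Z = hocolim_{S≠∅}QA_{PL}(Y_S^Z). Rational isomorphisms on π_{≥2} are preserved by finite homotopy limits. Also, the loop space of the Sullivan realisation of an augmented cdga A is naturally Map(QA,ℚ[−1]). So Lemma 6.1 gives

$$H^j(P_Z)\cong(\pi_j\mathcal M(Z)\otimes\mathbb Q)^\vee\qquad(j\ge2\text{ in range}). \tag{5}$$

For a cdga C, let τC denote C with its increasing multiplicative filtration by the truncations τ^{≤q}C. There is a natural quasi-isomorphism of algebras gr τC → H^*C. Derived indecomposables and homotopy colimits can be formed in filtered complexes. They commute with gr and with forgetting the filtration, because these functors are symmetric monoidal and preserve colimits. Define

$$F_Z=\operatorname*{hocolim}_{S\ne\emptyset}Q\,\tau C(\mathcal M_S^Z),\qquad F_+=\mathrm{hofib}(F_X\to F_D).$$

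The filtrations are bounded below and exhaustive, so their spectral sequences converge.

**Proposition 6.2.** *The following statements hold in range.*

1. *The E_1-pages of F_D and F_+ are H^\*(𝖪_0) and H^\*(𝖪_+).*
2. *For j ≥ 2 there is an exact sequence 0 → H^j(F_D) → 𝐓_j^∨ → Λ^{j+1} → 0.*
3. *For j ≥ 3, H^j(F_+) = 𝐒_{j−n}^∨. The spectral sequence of F_+ collapses at E_1.*

*Proof.* By Proposition 5.3, a relative Sullivan model of κ has generators only in degrees that tend to infinity with g. So in range

$$\mathrm{gr}\,F_Z\simeq\operatorname*{hocolim}_{S\neq\emptyset}Q\mathsf A_Z(H_S)\simeq Q\mathsf A_Z(0),$$

where the second equivalence is Lemma 2.2. This proves (1).

By (4), the diagram QC(BΓ_S) is constant in range, with cohomology Λ. Lemma 5.1 gives an exact sequence

$$\Lambda^j\to H^j(F_Z)\to H^j(P_Z)\to\Lambda^{j+1}\to H^{j+1}(F_Z).$$

For Z = D, the generators of B vanish already in H^*(ℳ_S), by Proposition 5.3. With (5) and Proposition 3.2, this proves (2).

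The Λ-terms for X and D agree. So in range F_+ is the fibre of P_X → P_D, and (5) and Proposition 3.2 give its cohomology. By Proposition 3.1, this cohomology is at least as large as the E_1-page in each degree j ≥ 3. Since the E_1-page starts in degree two, every differential vanishes. ∎

## 7. Moving the disc around a meridian

**Proposition 7.1.** *In range there is a map from the spectral sequence of F_+ to that of F_D, lowering degree and filtration by n. Up to sign, it is ρ on E_1, and it is dual to μ on the abutments.*

*Proof.* The summands attached to D_t move with t, so we use two sets of blocks. For S,T ⊂ {1,…,k}, let 𝒩_{S,T} → S^n be the following fibration. Its fibre over t is the moduli space of X with the blocks S attached to D and the blocks T attached to D_t. The boundary conditions depend on t, and the base points give a section. We have

$$\mathcal N_{S,\emptyset}=S^n\times\mathcal M_S^X,\qquad\text{and gluing maps}\quad S^n\times\mathcal M_T^D\to\mathcal N_{\emptyset,T}.$$

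All maps are over and under S^n. Use R = ℚ[η]/(η²), with |η| = n, as a model for S^n. Then the C(𝒩_{S,T}) are augmented R-algebras.

We model their cohomology by 𝖠_{S,T} = R⊗𝖠_X(H_S⊕H_T), with κ defined by the same fibre integrals as before. Three things must be specified.

*(a) The differential.* The proof of Lemma 5.2 applies, except that the collar now varies over S^n. The integral π_!(Σb_ia_ix) is therefore a multiple of η. Let γ_0 be the graph with one vertex, one loop and one hair. Correct the differential of γ_0 by this multiple of η. Then κ is a chain map.

By Proposition 5.3 and Leray–Hirsch over S^n, κ is a quasi-isomorphism in a range of degrees tending to infinity with g. If T = ∅, the correction is zero.

*(b) Restriction from (S,T) to (S',T').* The extra summands form product bundles. The class x restricts to 0 on the stationary ones and to η on the moving ones. So restriction projects all labels, with one exception. A vertex with one hair and two legs v,v' acquires the extra term ±η⟨v,v'⟩_{T∖T'}.

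Use the same rule on graphs, adding the extra term only for an isolated vertex of this kind. The rule is functorial and commutes with κ.

It is also a chain map. If cutting an edge isolates such a vertex, the extra term puts a label from H_{T∖T'} on the rest of the graph, and projection kills that label. On γ_0, any discrepancy is a multiple of η that is killed by κ, so it is zero.

Restriction to (∅,∅), followed by the standard augmentation, augments 𝖠_{S,T} over R.

*(c) Gluing.* On the inserted manifold, x restricts to η. So define

$$\Phi:\mathsf A_{\emptyset,T}\to R\otimes\mathsf A_D(H_T)$$

by deleting each hair and multiplying by η. If this creates an inadmissible vertex, the result is zero, unless that vertex is isolated with two legs. In that case replace it by their pairing. This map commutes with κ and with the maps in (b).

To see that Φ is a chain map, we need only consider a hair whose deletion creates an inadmissible vertex.

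- If the vertex meets two edges, their contractions cancel.
- If it meets one edge and one leg, contracting the edge cancels against cutting it.
- If it has two legs, it is a cocycle, and so is its image.
- The graph γ_0 is handled as in (b).

Now take filtered derived indecomposables of τC(𝒩_{S,T}) over τR. Let F' be their homotopy colimit over all (S,T) ≠ (∅,∅), and F'' the homotopy colimit over those with S = ∅. We obtain filtered R-linear maps

$$R\otimes F_X\longrightarrow F'\longleftarrow F''\longrightarrow R\otimes F_D . \tag{6}$$

In range, (a)–(c) describe their associated graded maps. The graph models of the first three terms map compatibly to Q_R𝖠_{∅,∅} = R⊗𝖪. These maps are quasi-isomorphisms in range, because modulo η this is Lemma 2.2.

So the first two arrows of (6) induce isomorphisms of spectral sequences in range. On E_1, the resulting composite is induced by Φ for H = 0. Restrict to F_+ and take the coefficient of η. This gives ρ.

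Finally, forget the filtrations. The zigzag (6) maps to its value at (∅,∅), which is the map

$$R\otimes QA_{PL}(\mathcal M^X_\emptyset)\to R\otimes QA_{PL}(\mathcal M(D))$$

induced by the family D_t ⊂ X. Its η-coefficient is dual to μ. ∎

**Corollary 7.2.** *For j ≥ 2 in range, the map 𝐔_j^∨ → 𝐓_j^∨ is injective with image H^j(F_D).*

*Proof.* The map of Proposition 7.1 is surjective on E_1, by Lemma 2.3. Its source collapses, by Proposition 6.2(3). So its target collapses too, and the map is surjective on the abutments.

By Proposition 3.2, the composite 𝐒_j^∨ → 𝐔_j^∨ → 𝐓_j^∨ therefore has image H^j(F_D), and this image has dimension dim H^j(𝖪_0). By Proposition 3.1, that number is at least dim 𝐔_j. ∎

Since N was arbitrary, we have for every j ≥ 2 an exact sequence

$$0\to\mathbf U_j^\vee\to\mathbf T_j^\vee\to\Lambda^{j+1}\to0. \tag{7}$$

## 8. Proofs of the theorems

**Theorem A for d = 2n.** The space Λ^{j+1} is spanned by σ_i if j+d = 4i−1, and is zero otherwise. By (7), it suffices to show that the Hirzebruch class ℒ_i, viewed as a functional on 𝐓_j = π_{4i}BTop(d)⊗ℚ, has nonzero image in Λ^{j+1}. The argument is that of [We, KRW3].

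By the family signature theorem for topological bundles [RW2], σ_i pulls back on BHomeo_∂(W_{g,1}) to a nonzero multiple of the fibre integral of ℒ_i. Fix a cochain there that exhibits this equality. A framing trivialises ℒ_i, so we obtain a cochain on ℳ_S^D with coboundary σ_i.

Its restriction to Y_S^D is a cocycle. The connecting map of Lemma 5.1 sends the class of this cocycle to ±σ_i.

On ℳ(D) ≃ Ω_0^dTop(d), the topological bundle is trivial and only the framing varies. So the cocycle restricts there to a nonzero multiple of the (d+1)-fold looping of ℒ_i, as required.

**Theorem A for d = 2n+1.** Put B_p = Top×Aut(E_p^ℚ). Compare the long exact sequences in rational homotopy of the pairs

$$(\mathrm{Top}(d),\mathrm{Top}(d-1))\longrightarrow(B_d,B_{d-1}).$$

By the even case, the map on the subspaces is an isomorphism in degrees at least d+1. By (7), the map on relative groups in degree i ≥ d+2 is surjective, with kernel K_{i−d+1}(ℤ)⊗ℚ. A diagram chase shows that π_iTop(d)⊗ℚ → π_iB_d⊗ℚ is surjective with the same kernel. ∎

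**Theorem B.** For j = 1 both sides vanish, since π_1BDiff_∂(D^d) = Θ_{d+1} is finite.

Let j ≥ 2. The Euler and Pontryagin classes show that O(d) → Top(d) is injective on rational homotopy groups. By Morlet's equivalence, π_jBDiff_∂(D^d)⊗ℚ is its cokernel in degree j+d. In these degrees, O(d) accounts exactly for the Pontryagin classes p_i with 2i < d. The remaining Pontryagin classes give P_j, and Theorem A and (F1) give the other two summands. ∎

## References

- [BW1] P. Boavida de Brito, M. Weiss, *Spaces of smooth embeddings and configuration categories*, J. Topol. 11 (2018).
- [BW2] P. Boavida de Brito, M. Weiss, *The configuration category of a product*, Proc. AMS 146 (2018).
- [BW3] P. Boavida de Brito, M. Weiss, *The torus trick for configuration categories*, arXiv preprint (2024).
- [Bo] A. Borel, *Stable real cohomology of arithmetic groups*, I (1974) and II (1981).
- [BoW] B. Botvinnik, T. Watanabe, *Brunnian links and Kontsevich graph complex I*, arXiv:2601.08200.
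- [BL] D. Burghelea, R. Lashof, *The homotopy type of the space of diffeomorphisms I*, Trans. AMS 196 (1974).
- [CGP] M. Chan, S. Galatius, S. Payne, *Tropical curves, graph complexes, and top weight cohomology of M_g*, J. AMS 34 (2021); *Topology of moduli spaces of tropical curves with marked points* (2022).
- [CEF] T. Church, J. Ellenberg, B. Farb, *FI-modules and stability for representations of symmetric groups*, Duke Math. J. 164 (2015).
- [FH] F. T. Farrell, W.-C. Hsiang, *On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds* (1978).
- [FNW] M. Felder, F. Naef, T. Willwacher, *Stable cohomology of graph complexes*, Selecta Math. 29 (2023).
- [FTW] B. Fresse, V. Turchin, T. Willwacher, *The rational homotopy of mapping spaces of E_n operads*, arXiv:1703.06123.
- [FW] B. Fresse, T. Willwacher, *Mapping spaces for dg Hopf cooperads and homotopy automorphisms of the rationalization of E_n-operads*, arXiv preprint (2020).
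- [GRW] S. Galatius, O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds II*, Ann. Math. 186 (2017).
- [GK] T. Goodwillie, J. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015).
- [GW] M. Weiss (Part I); T. Goodwillie, M. Weiss (Part II), *Embeddings from the point of view of immersion theory*, Geom. Topol. 3 (1999).
- [Ha] S. Halperin, *Lectures on minimal models*, Mém. SMF (1983).
- [KS] R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations* (1977).
- [Kra] M. Krannich, *A homological approach to pseudoisotopy theory I*, Invent. Math. 227 (2022).
- [KK1] M. Krannich, A. Kupers, *The Disc-structure space*, arXiv:2205.01755.
- [KK2] M. Krannich, A. Kupers, *Pontryagin–Weiss classes and a rational decomposition of spaces of homeomorphisms*, arXiv:2504.20265.
- [KrRW] M. Krannich, O. Randal-Williams, *Diffeomorphisms of discs and the second Weiss derivative of BTop(−)*, arXiv:2109.03500.
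- [Kre] M. Kreck, *Isotopy classes of diffeomorphisms of (k−1)-connected almost-parallelizable 2k-manifolds*, LNM 763 (1979).
- [Ku] A. Kupers, *Some finiteness results for groups of automorphisms of manifolds*, Geom. Topol. 23 (2019).
- [KRW1] A. Kupers, O. Randal-Williams, *On the cohomology of Torelli groups*, Forum Math. Pi 8 (2020).
- [KRW2] A. Kupers, O. Randal-Williams, *The cohomology of Torelli groups is algebraic*, Forum Math. Sigma 8 (2020).
- [KRW3] A. Kupers, O. Randal-Williams, *On diffeomorphisms of even-dimensional discs*, arXiv:2007.13884.
- [KRW4] A. Kupers, O. Randal-Williams, *On the Torelli Lie algebra*, Forum Math. Pi 11 (2023).
- [La] R. Lashof, *Embedding spaces*, Illinois J. Math. 20 (1976).
- [LS] J.-S. Li, B. Sun, *Low degree cohomologies of congruence groups*, Sci. China Math. 62 (2019).
- [LF] J. Lobo Fernandes, *Stable moduli spaces of odd-dimensional manifold triads*, arXiv:2510.17986.
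- [RW1] O. Randal-Williams, *Diffeomorphisms of discs*, Proc. ICM 2022, arXiv:2201.02380.
- [RW2] O. Randal-Williams, *The family signature theorem*, Proc. Roy. Soc. Edinburgh A (2024).
- [Ts] B. Tshishiku, *Borel's stable range for the cohomology of arithmetic groups*, J. Lie Theory 29 (2019).
- [TW] V. Turchin, T. Willwacher, *Relative (non-)formality of the little cubes operads and the algebraic Cerf lemma*, arXiv:1409.0163.
- [Wa] T. Watanabe, *On Kontsevich's characteristic classes for higher-dimensional sphere bundles II*, J. Topol. 2 (2009); *Some exotic nontrivial elements of the rational homotopy groups of Diff(S⁴)* and its addendum, arXiv preprints.
- [We] M. Weiss, *Rational Pontryagin classes of Euclidean fiber bundles*, Geom. Topol. 25 (2021).
- [Wi] T. Willwacher, *The oriented graph complexes*, Comm. Math. Phys. 334 (2015).
- [Ži] M. Živković, *Multi-directed graph complexes and quasi-isomorphisms between them*, I and II.
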